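\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Unlikely intersections in products of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\dots,f_N$ be polynomial automorphisms of the affine plane over
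$\Qb$ with a common dynamical degree $\delta\ge2$. We prove the dynamical
Zilber--Pink conjecture for $f_1\times\dots\times f_N$, in Pink's form,
for all subvarieties of dimension at most three and for non-degenerate
subvarieties of any dimension. We also prove the analogue of Habegger's
bounded height theorem in every dimension. The main ingredient is a
Bogomolov-type theorem in which only the forward canonical heights are
assumed to be small.
\end{abstract}

\maketitle

\section*{Introduction and statement of results}

A guiding principle in Diophantine geometry, the Zilber--Pink conjecture,
predicts that a variety rarely meets special subvarieties whose codimension
exceeds its dimension. In algebraic tori, the case of curves is due to
Bombieri--Masser--Zannier \cite{BMZ} and Maurin \cite{Ma}, and Habegger
\cite{Ha} proved the bounded height conjecture. For abelian varieties, see
the recent preprint \cite{OA}. In dynamics, Ghioca and Nguyen \cite{GN1}
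proved a bounded height theorem for products of polynomials in one variable
and raised the corresponding Zilber--Pink problem, which they solved for
curves and in small codimension \cite{GN2}. For one automorphism of the
plane, the problem is the dynamical Manin--Mumford conjecture of Dujardin
and Favre \cite{DF}, recently proved by Gauthier and Zhang \cite{GZ}. In
this paper, we treat products of any number of plane automorphisms.

Let $f_1,\dots,f_N$ be polynomial automorphisms of $\Aff^2$ over $\Qb$,
all with the same dynamical degree
$\delta=\lim_n(\deg f_i^n)^{1/n}\ge2$. The main example is
$f_1=\dots=f_N$. We put $X=(\Aff^2)^N$, with projections
$x_1,\dots,x_N$ to $\Aff^2$.

A \emph{link} from $f$ to $g$ is an automorphism $u$ of $\Aff^2$ such that
$uf^m=g^mu$ for some $m\ge1$. A \emph{symmetry} from $f$ to $g$ is a link
from $f$ to $g$ or to $g^{-1}$. A \emph{mirror} of $f$ is an irreducible
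curve fixed pointwise by a symmetry $u\ne\mathrm{id}$ from $f$ to $f$.
Such a symmetry reverses an iterate of $f$, and mirrors are exactly the
curves with infinitely many periodic points \cite{DF,GZ}.

Partition $\{1,\dots,N\}$ into blocks. In each block choose a base index
$i$, a set $S$ which is $\Aff^2$, a mirror of $f_i$ or a point, and
symmetries $u_j$ from $f_i$ to $f_j$ for the other indices $j$ of the
block. The conditions
\[
x_i\in S,\qquad x_j=u_j(x_i),
\]
imposed for all blocks, define a \emph{weakly special} subvariety of $X$.
It is \emph{special} if every point used as an $S$ is periodic. Let
$X^{[c]}$ be the union of the special subvarieties of codimension at least
$c$. We say that an irreducible subvariety $Y$ is \emph{non-degenerate} if
its projection to any $k$ factors has dimension $\min\{2k,\dim Y\}$.
A general complete intersection is an example.

In Pink's form, the conjecture says that $Y\cap X^{[\dim Y+1]}$ is not
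Zariski dense in $Y$ unless $Y$ lies in a proper special subvariety. Our
first result is the following.

\begin{Main}\label{thm:A}
Let $Y\subset X$ be an irreducible subvariety over $\Qb$ that lies in no
proper special subvariety.
\begin{enumerate}
\item If $\dim Y\le3$, or if $Y$ is non-degenerate, then
$Y\cap X^{[\dim Y+1]}$ is not Zariski dense in $Y$.
\item No subset of $Y\cap X^{[\dim Y+1]}$ of bounded height is Zariski
dense in $Y$.
\item If $\dim Y\ge3$, then $Y\cap X^{[2\dim Y-2]}$ is not Zariski dense
in $Y$.
\end{enumerate}
\end{Main}

In particular, such a curve meets $X^{[2]}$ in a finite set. For $N=1$
this is the theorem of \cite{GZ} over $\Qb$. We know of no earlier result
of this generality for $N\ge2$. For degenerate $Y$ of dimension at least
four we obtain only (2) and (3), and the full conjecture remains open.

An irreducible subvariety $A\subset Y$ is called \emph{anomalous} if
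$\dim A>\max\{0,\dim Y-\codim W\}$ for some weakly special $W\supset A$.
Let $Y^{oa}$ be the complement in $Y$ of all anomalous subvarieties.
The next theorem has no restriction on the dimension.

\begin{Main}\label{thm:B}
For every irreducible subvariety $Y\subset X$ over $\Qb$, the set
$Y^{oa}\cap X^{[\dim Y]}$ has bounded height, and
$Y^{oa}\cap X^{[\dim Y+1]}$ is finite.
\end{Main}

Each factor carries a forward and a backward canonical height, constructed
by Kawaguchi \cite{Ka}. On special subvarieties of large complexity, some
of these $2N$ heights become negligible, but usually only one of the two
on a given factor. We therefore need the following one-sided theorem.
Here $\hh_g$ is the forward canonical height of $g$. A sequence in $Z$ is
\emph{generic} if each proper subvariety contains only finitely many of
its terms.

\begin{Main}\label{thm:C}
Let $g_1,\dots,g_s$ be automorphisms of $\Aff^2$ over $\Qb$ of dynamical
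degree $\delta$. Let $Z\subset(\Aff^2)^s$ be an irreducible subvariety with
a generic sequence along which $\hh_{g_i}\circ x_i\to0$ for all $i$.
If $s>\dim Z$, then on $Z$ either some $x_i$ is constant, or
$x_j=u\circ x_i$ for some $i\ne j$ and some link $u$ from $g_i$ to $g_j$.
\end{Main}

The paper is arranged as follows. In \S\ref{sec:review} we collect known
facts. In \S\ref{sec:geometry} we study periodic subvarieties and
B\"ottcher forms. In \S\ref{sec:relations} we exclude linear relations
among these forms by Mahler's method. In \S\ref{sec:inequality} we deduce
a height inequality. We prove Theorem~\ref{thm:C} in \S\ref{sec:small},
and Theorems~\ref{thm:A} and~\ref{thm:B} in \S\ref{sec:special}.

\section{Brief review of heights and H\'enon maps}\label{sec:review}

In this section we fix notation and state the results that we quote.

By a \emph{H\'enon map} we mean a composite, of total degree $\delta$, of
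maps $(\xi,\eta)\mapsto(\eta,p(\eta)-a\xi)$ with $a\ne0$ and $\deg p\ge2$.
By \cite{FM}, every automorphism of dynamical degree $\delta$ is conjugate
to one, so we assume from now on that all $f_i$ and $g_i$ are H\'enon maps.
The inverse of a H\'enon map becomes a H\'enon map when the coordinates are
exchanged. We write $h$ for the naive height, and $a\asymp b$ if
$C^{-1}a\le b\le Ca$ for a constant $C$.

\begin{Theorem}[\cite{Ka}, \S\S4--5]\label{thm:heights}
Let $g$ be a H\'enon map over $\Qb$, and put
$\hh_{g^{\pm1}}=\limsup_n\delta^{-n}h\circ g^{\pm n}$. Then
$\hh_{g^{\pm1}}\circ g=\delta^{\pm1}\hh_{g^{\pm1}}$, and each of the two
functions vanishes exactly at the periodic points. Moreover,
\[
\hh_{g^{\pm1}}\le h+C,\qquad h\le\hh_g+\hh_{g^{-1}}+C .
\]
\end{Theorem}

Applied at $g^n(x)$, the last inequality gives
\begin{equation}\label{eq:orbit}
h(g^n(x))\le\delta^n\hh_g(x)+\delta^{-n}\hh_{g^{-1}}(x)+C .
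\end{equation}
If $u$ is a link from $g$ to $g'$, the definition shows that
$\hh_{g'}\circ u\asymp\hh_g$.

\begin{Theorem}[\cite{BS}, \cite{HO}, \cite{Br}]\label{thm:henon}
Let $g$ be a H\'enon map over $\CC$, and let $o=[0:1:0]\in\PP^2$.
\begin{enumerate}
\item The functions $\delta^{-n}\log^+|\eta\circ g^n|$ converge locally
uniformly to a continuous plurisubharmonic function $G$, pluriharmonic
where it is positive. Forward orbits are uniformly bounded on compact
subsets of $\{G=0\}$. On compact subsets of $\{G>0\}$ we have
$\dist(g^n(x),o)\le\exp(-c\delta^n)$ for large $n$.
\item Near $o$ we have $G=\log|\varphi|$, where
$\varphi\circ g=\varphi^\delta$ and $\varphi/\eta$ is a holomorphic unit
at $o$.
\item Some iterate of $g$ sends a given branch at infinity of an algebraic
curve to a branch through $o$. Hence $\deg g^n(C)\to\infty$ for every
curve $C$.
\item No algebraic foliation is invariant under $g$.
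\end{enumerate}
\end{Theorem}

We call $\omega=2\partial G$, defined on $\{G>0\}$, the
\emph{B\"ottcher form}. It satisfies $g^*\omega=\delta\omega$. Near $o$ we
write $\omega=d\log\varphi=\alpha\,d\xi+\beta\,d\eta$. By (2), $\alpha$ and
$\beta$ are holomorphic at $o$ in the coordinates $(\xi/\eta,1/\eta)$.

A H\'enon map $g$ translates an axis in the Bass--Serre tree of
$\operatorname{Aut}(\Aff^2)$. Lamy \cite[\S4]{La} showed that
$\langle g\rangle$ has finite index in the stabilizer of the oriented axis.
Automorphisms of bounded degree move a vertex by a bounded amount, so this
gives the following.

\begin{Theorem}\label{thm:Lamy}
Let $g,g'$ be H\'enon maps. The links from $g$ to $g'$ form a finite union
of sets $\{ug^n\mid n\in\ZZ\}$. If $u$ is an automorphism such that
$\deg(g'^{\,n}ug^{-n})$ is bounded for $n\in\ZZ$, then $u$ is a link.
\end{Theorem}

In particular, links are countable in number, so they are defined over
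$\Qb$ whenever $g$ and $g'$ are. Given maps $x_i,x_j$ to $\Aff^2$, we say
that they are \emph{linked} if $x_j=u\circ x_i$ for a link $u$ from $g_i$
to $g_j$.

Finally, we use Rado's theorem \cite[\S11.2]{Ox}. Let $(A_e)_{e\in E}$ be a
finite family of finite subsets of a function field. One can choose $m$
algebraically independent elements, from sets with $m$ distinct indices,
if and only if
$\operatorname{tr.deg}(\bigcup_{e\in I}A_e)+|E\setminus I|\ge m$ for all
$I\subset E$.

\section{Geometric properties of products of H\'enon maps}
\label{sec:geometry}

In this section and the next we work over $\CC$, with
$F=g_1\times\dots\times g_s$. For $g\times g^{-1}$, the following lemma is
in \cite[\S2]{GZ}.

\begin{Lemma}\label{lem:periodic}
Let $B\subsetneq(\Aff^2)^s$ be an irreducible $F$-periodic subvariety.
Then on $B$ some $x_i$ is constant, or two of the $x_i$ are linked.
\end{Lemma}

\begin{proof}
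There is no periodic hypersurface. Indeed, if its equation involved $x_s$,
say, then a general fibre over $(x_1,\dots,x_{s-1})$ would be a curve whose
images under an iterate of $g_s$ have bounded degree. This contradicts
Theorem~\ref{thm:henon}(3). Since affine space is simply connected, purity
of the branch locus now gives:
\begin{quote}
$(*)$ A finite extension of the function field of $(\Aff^2)^s$, to which an
iterate of $F$ lifts as an automorphism, is trivial.
\end{quote}

After iterating and forgetting factors, we may assume that $F(B)=B$ and
that $B$ dominates every product of $s-1$ factors. If $s=1$, then $B$ is a
point. If $s\ge2$, then $\dim B=2s-2$, and by $(*)$ we have
$x_s=R(x_1,x')$ on $B$, with $R$ rational and $x'=(x_2,\dots,x_{s-1})$.
The polar locus of $R$ is invariant, so $R$ is a polynomial map. In the
same way $x_1$ is a polynomial function of $(x',x_s)$. Thus
$u_{x'}=R(\cdot,x')$ is an automorphism for every $x'$. The maps
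$g_s^nu_{x'}g_1^{-n}$ belong to the same family, so their degrees are
bounded. By Theorem~\ref{thm:Lamy}, $u_{x'}$ is a link. Links being
countable, it does not depend on $x'$.
\end{proof}

Let $K=\CC(x_1,\dots,x_s)$. Let $\OO$ be the ring of holomorphic germs at
$\mathbf o=(o,\dots,o)\in(\PP^2)^s$, and $\MM\supset K$ its fraction field.

\begin{Lemma}\label{lem:independent}
The $3^s$ products $a_1(x_1)\cdots a_s(x_s)$ with
$a_i\in\{1,\alpha_i,\beta_i\}$ are linearly independent over
$\overline K$.
\end{Lemma}

\begin{proof}
It suffices to work over the algebraic closure $K'$ of $K$ in $\MM$, since
$\MM$ and $\overline K$ are linearly disjoint over $K'$.

Let $s=1$. A relation is a vector field $\theta$ over $K'$ with
$\omega(\theta)\in K'$. These vector fields form a $K'$-vector space, stable
under pull-back by $g$. If it has dimension one, it defines an invariant
line field over $K'$. If it has dimension two, then $\ker\omega$ is such a
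line field. The Zariski closure of the graph of this line field is an
invariant irreducible surface, generically finite over $\Aff^2$. By $(*)$
it is birational to $\Aff^2$. We get an invariant algebraic foliation,
contrary to Theorem~\ref{thm:henon}(4).

In general, write a relation as $A+\alpha_1A'+\beta_1A''=0$. Fixing
$x_2,\dots,x_s$ at general points near $o$ and using the case $s=1$, we
find $A=A'=A''=0$. Now fix $x_1$ and use induction.
\end{proof}

\section{Linear relations among B\"ottcher forms}\label{sec:relations}

In this section we show that the independence in
Lemma~\ref{lem:independent} persists along curves. We use an auxiliary
polynomial as in Mahler's method (cf.\ \cite{AF}). A related algebraicity
criterion of Xie \cite{Xie} is used in \cite{GZ}.

Let $T=(\CC\oplus\CC^2)^{\otimes s}$, where $\CC^2$ is viewed as the tangent
space of the plane. If $G_i(x_i)>0$ for all $i$, we have the linear form
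\[
\ell_x=\bigotimes_{i=1}^s\bigl(1\oplus\omega_i(x_i)\bigr)\colon T\to\CC .
\]

\begin{Proposition}\label{prop:relation}
Let $S$ be a connected Riemann surface, and let
$\gamma=(x,Q)\colon S\to(\CC^2)^s\times T$ be holomorphic, with
$Q\not\equiv0$. Assume that the $x_i$ are non-constant and pairwise
unlinked. Suppose that $\ell_x(Q)=0$ on a non-empty open set $U$ on which
all $G_i\circ x_i$ are positive. Then:
\begin{enumerate}
\item The common zeros of the $G_i\circ x_i$ have no accumulation point
in $S$.
\item If $S$ and $\gamma$ are algebraic, then $U$ is not a punctured
neighbourhood of a place at which all $x_i$ are unbounded.
\end{enumerate}
\end{Proposition}

\begin{proof}
The polynomial automorphism
\[
\Phi(x,Q)=\Bigl(F(x),\ \bigotimes_i(1\oplus\delta^{-1}Dg_i(x_i))\,Q\Bigr)
\]
preserves $\ell_x(Q)$. Let $W$ be minimal among the irreducible
$\Phi$-periodic subvarieties that contain $\gamma(S)$ and are stable under
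scaling of $Q$. Replacing the $g_i$ by a common iterate, we assume
$\Phi(W)=W$. By Lemma~\ref{lem:periodic}, $W$ dominates $(\Aff^2)^s$.
If a polynomial $P$, homogeneous in $Q$, vanishes on $\Phi^n\gamma(S)$ for
all large $n$, then it vanishes on $W$. Indeed, the closure of the cone
over these sets is $\Phi$-invariant, and one of its components contains
$\gamma(S)$. We shall construct a polynomial that violates this.

\textbf{Step 1.} Let $I\subset K[Q]$ be the ideal of the generic fibre of
$W$. This fibre is a cone of positive dimension. Let $a(k)$ be its Hilbert
function. The ring $\MM[Q]/I\MM[Q]$ is reduced, and $\ell$ is not a zero
divisor in it. Otherwise $\ell$ would vanish on a geometric component of
the cone, hence at a non-zero $\overline K$-point, contrary to
Lemma~\ref{lem:independent}.

Let $I_0\subset\OO[Q]$ be generated by those elements of $I$ that are
regular at $\mathbf o$. Then the $\OO$-module
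$M=(\OO[Q]/(\ell,I_0))_k$ has rank $a(k)-a(k-1)$. If $\mathfrak m$ is the
maximal ideal of $\OO$, we get
\[
\dim_\CC M/\mathfrak m^tM=(a(k)-a(k-1))\,t^{2s}/(2s)!+O(t^{2s-1}).
\]
Choose monomials $b_1,\dots,b_{a(k)}$ that form a basis of $(K[Q]/I)_k$.
The polynomials $P=\sum_jP_j(x)b_j(Q)$, with $P_j$ of degree at most $L$ in
each $x_i$, form a space of dimension at least $a(k)(L^2/2)^s$. None of
them except $0$ vanishes on $W$.

Let $\kappa\ge1$ be an integer. Since $a(k)-a(k-1)=o(a(k))$, we may choose
first $k$, and then $L\ge k$, so large that some such $P\ne0$ has
$P/(\eta_1\cdots\eta_s)^L$ equal to zero in $M/\mathfrak m^{\kappa L}M$.
At the points of $W$ with $x$ near $\mathbf o$ and $\ell_x(Q)=0$, we then
have
\begin{equation}\label{eq:small}
|P(x,Q)|\le C\dist(x,\mathbf o)^{\kappa L}\,\|x\|^{sL}\,\|Q\|^k .
\end{equation}
Put $\psi_n=P\circ\Phi^n\circ\gamma$. In the next two steps, $c$ and $C_1$
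are positive constants independent of $\kappa$ and $P$.

\textbf{Step 2.} Suppose that (2) fails. The coordinates of $\Phi^n\gamma$
have $O(\delta^n)$ poles, so $\psi_n$ has at most $C_1L\delta^n$ poles. At
the given place, the local coordinates at $\mathbf o$ of $F^n\circ x$
vanish to order at least $c\delta^n$ for large $n$. By \eqref{eq:small},
$\psi_n$ has order at least $(c\kappa-C_1)L\delta^n$ there. For large
$\kappa$ this forces $\psi_n=0$ for all large $n$, a contradiction.

\textbf{Step 3.} Suppose that (1) fails. Let $\Sigma\subset S$ be an
infinite compact set of common zeros, and $\Delta\Subset U$ a disc. Choose
a connected open set $S'\Subset S$ containing $\Sigma$ and
$\overline\Delta$. For large $n$, \eqref{eq:small} gives
\[
\log|\psi_n|\le(C_1-c\kappa)L\delta^n\ \text{ on }\Delta,
\qquad\text{while}\quad
\log|\psi_n|\le C_1L\delta^n\ \text{ on }S'.
\]
For large $\kappa$, the two-constants theorem yields
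$|\psi_n|\le\exp(-\delta^n)$ on $\Sigma$ for all large $n$.

On $\Sigma$, the maps $F^n\circ x$ are uniformly bounded, so
$\|\Phi^n\gamma\|\le C^n$. Hence the polynomials $R$ such that
\[
\sup_\Sigma|R\circ\Phi^n\circ\gamma|=O(\exp(-\varepsilon\delta^n))
\quad\text{for some }\varepsilon>0
\]
form an ideal $J$. It contains $P$ and is stable under composition with
$\Phi^{\pm1}$. Let $\mathbf R$ be a column of generators of $J$, and write
$\mathbf R\circ\Phi^{-1}=A\mathbf R$ with a polynomial matrix $A$. Then
\[
\mathbf R(\gamma)=A(\Phi\gamma)\cdots A(\Phi^n\gamma)\,
\mathbf R(\Phi^n\gamma)
=O\bigl(C^{n^2}\exp(-\varepsilon\delta^n)\bigr)
\quad\text{on }\Sigma .
\]
So every element of $J$ vanishes on $\gamma(\Sigma)$, hence on $\gamma(S)$.
In particular $\psi_n=0$ for all $n$, a contradiction.
\end{proof}

For other rigidity results on slices of Julia sets, see \cite{CD}. We need
the following one.

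\begin{Corollary}\label{cor:disc}
Let $x_0,x_1\colon\DD\to\CC^2$ be holomorphic, and let $c>0$. If
$v=G_0\circ x_0-c\,G_1\circ x_1$ is harmonic and $G_0\circ x_0$ is not,
then $x_0$ and $x_1$ are linked.
\end{Corollary}

\begin{proof}
The two functions $G_i\circ x_i$ have proportional non-zero Laplacians, and
both vanish on their common support. By continuity, this support has no
isolated point. Let $t$ be the coordinate of $\DD$, so that
$v_t=\partial v/\partial t$ is holomorphic.

If both functions are positive somewhere, then
$\omega_0(x_0')-c\,\omega_1(x_1')-2v_t=0$ there. We conclude by
Proposition~\ref{prop:relation}(1) with
$Q=x_0'\otimes1-c\,(1\otimes x_1')-2v_t\,(1\otimes1)$. Otherwise
$\omega_0(x_0')-2v_t=0$ on $\{G_0\circ x_0>0\}$, which contradicts the same
proposition with $s=1$.
\end{proof}

\section{A height inequality}\label{sec:inequality}

In this section we bound the naive height in terms of forward heights. The
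passage from degrees to heights through Siu's inequality follows
\cite{Ha}. We write $x_I=(x_i)_{i\in I}$ and
$y_{i,n}=\eta\circ g_i^n\circ x_i$.

\begin{Proposition}\label{prop:height}
Let $Z$ be an irreducible affine variety over $\Qb$ of dimension $b+r$.
Let $t\colon Z\to\Aff^b$ and $x_1,\dots,x_r\colon Z\to\Aff^2$ be morphisms.
Assume that the $x_i$ are pairwise unlinked, and that
$\dim(t,x_I)(Z)\ge b+|I|$ for all $I\subset\{1,\dots,r\}$.
\begin{enumerate}
\item There is $c>0$ such that, for large $n$, the map
$(t,y_{1,n},\dots,y_{r,n})$ is generically finite of degree at least
$c\delta^{nr}$.
\item On a dense open subset of $Z$, we have
$h\le C\bigl(1+h\circ t+\sum_i\hh_{g_i}\circ x_i\bigr)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) We may assume $r\ge1$. By Rado's theorem, we can choose a coordinate
$\lambda_i$ of each $x_i$ so that $(t,\lambda)$ is generically finite.
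Choose $z_0\in Z(\CC)$ at which this map is \'etale, and which lies outside
the countably many loci $x_j=u\circ x_i$. Take a line through
$(t,\lambda)(z_0)$ on which $t$ is constant and no $\lambda_i$ is. Let $S$
be the component through $z_0$ of its preimage in the \'etale locus. On $S$
the $x_i$ are pairwise unlinked, and there is a place at which all of them
are unbounded.

Consider the tensor
\[
Q=\sum_{\sigma\in\mathfrak S_r}\operatorname{sgn}(\sigma)\,
\frac{\partial x_1}{\partial\lambda_{\sigma(1)}}\otimes\dots\otimes
\frac{\partial x_r}{\partial\lambda_{\sigma(r)}} .
\]
Its pairing with $d\lambda_1\otimes\dots\otimes d\lambda_r$ is $1$, and
$\ell_x(Q)=\det(\omega_i(\partial x_i/\partial\lambda_j))$. By
Proposition~\ref{prop:relation}(2), this determinant is non-zero at some
point where all $G_i\circ x_i$ are positive. Near that point, $t$ and
primitives $L_i$ of the forms $x_i^*\omega_i$ are local coordinates.

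By Theorem~\ref{thm:henon}(2), for suitable primitives we have
$y_{i,n}=\exp(\delta^nL_{i,n})$, with $L_{i,n}\to L_i$ uniformly. For large
$n$, the map $(t,L_{1,n},\dots,L_{r,n})$ is therefore a biholomorphism from
some open set onto a fixed polydisc. Counting the translates of a point by
$2\pi\sqrt{-1}\,\delta^{-n}\ZZ^r$, we find a fibre of
$(t,y_{1,n},\dots,y_{r,n})$ with at least $c\delta^{nr}$ isolated points.

(2) Put $D=\delta^n$ and $m=b+r$, and let $H$ be the hyperplane class of
the projective closure of $Z$. On a suitable model, the class
$M=D\,t^*\OO(1)+\sum_iy_{i,n}^*\OO(1)$ is nef, and $CDH-M$ is effective with
$C$ independent of $n$. Hence $M^{m-1}\cdot H=O(D^{m-1})$, while
$M^m\ge cD^m$ by (1). By Siu's inequality \cite[Theorem~2.2.15]{Laz},
$M-\varepsilon DH$ is big for some $\varepsilon>0$ independent of $n$. On a
dense open set, \eqref{eq:orbit} now gives
\[
\varepsilon h\le h\circ t+\sum_i\hh_{g_i}\circ x_i+C'D^{-2}h+C_n ,
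\]
with $C'$ independent of $n$. Fix $n$ with $C'D^{-2}<\varepsilon/2$.
\end{proof}

\section{Points of small forward height}\label{sec:small}

In this section we prove Theorem~\ref{thm:C}. We cut $Z$ down to curves of
growing degree, and extract from them a disc to which
Corollary~\ref{cor:disc} applies. We use the following remark three times.
\begin{quote}
$(**)$ If non-negative functions $q_1,q_2,\dots$ on a finite set have
averages at most $C_1,C_2,\dots$, then at some point $q_j\le2^jC_j$ for all
$j$.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that the $x_i$ are non-constant and pairwise unlinked. Project to a
minimal set $I$ of indices with $\dim x_I(Z)<|I|$. We may thus assume that
the indices are $0,\dots,r$, that $\dim Z=r\ge1$, and that any $r$ of the
$x_i$ satisfy the hypotheses of Proposition~\ref{prop:height} with $b=0$.
In particular, the given generic sequence has bounded height.

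Let $k$ be a number field of definition for $Z$ and the $g_i$. Choose
non-zero regular functions $R_1,R_2,\dots$ on $Z$, defined over $k$, such
that each locus $x_1=u\circ x_0$ with $u$ a link lies in some $\{R_j=0\}$.
For large $n$ put $D=\delta^n$ and $y_i=y_{i,n}$. All implied constants
below are independent of $n$.

\textbf{Step 1.} We estimate arithmetic intersection numbers, normalized so
that they do not depend on the ground field. Give $\OO(1)$ its standard
adelic metric. Let $\overline M_i$, $\overline H_0$ and $\overline H_j$
$(1\le j\le n)$ be its pull-backs by $y_i$, by $Z\subset\PP^{2r+2}$ and by
$R_j$, on a smooth projective model of $Z$. All of them are nef. For a fixed
twist $\overline H$ of $\overline H_0$ by constants, the differences
$D\overline H-\overline M_i$ and $C_j\overline H-\overline H_j$ are
effective. Hence
\begin{equation}\label{eq:int1}
\overline H_j\cdot\overline M_0\cdot\overline M_2\cdots\overline M_r
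=O_j(D^r).
\end{equation}

By \eqref{eq:orbit} and the generic sequence, the essential minimum of
$\overline M=\sum_i\overline M_i$ is $O(1)$. The class $M$ is big, with
$M^r=O(D^r)$. Zhang's inequality \cite[Theorem~5.2]{Zh}, which extends to
nef and big classes by perturbation, gives $\overline M^{r+1}=O(D^r)$.
Therefore
\begin{equation}\label{eq:int2}
\overline M_0\cdot\overline M_1\cdots\overline M_r=O(D^r).
\end{equation}
This saves a factor $D$ over the trivial bound.

\textbf{Step 2.} Choose successively general roots of unity
$\zeta_2,\dots,\zeta_r$, and let $\Gamma$ be the smooth curve
$\{y_2=\zeta_2,\dots,y_r=\zeta_r\}$ on the model. If $r=1$, it is the model
itself. By Stein factorization, all components of $\Gamma$ have the same
degrees with respect to our bundles. None of them lies in $\{R_j=0\}$ for
$j\le n$. Let $\Lambda$ be $D^{r-1}$ divided by the number of components.
By Proposition~\ref{prop:height}(1), each component $C$ satisfies
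\[
1\le H_0\cdot C=O(\Lambda),\qquad
M_0\cdot C\asymp M_1\cdot C\asymp D\Lambda .
\]

The section $y_i-\zeta_i$ has norm at most $2$ at the infinite places and
at most $1$ at the finite places. So replacing a factor $\overline M_i$ by
the divisor of this section increases \eqref{eq:int1} and \eqref{eq:int2}
by at most $\log2$ times a geometric intersection number of the same order.
By $(**)$, some component $C$ satisfies
\begin{equation}\label{eq:curve}
\overline M_0\cdot\overline M_1\cdot C=O(D\Lambda),\qquad
\overline H_j\cdot\overline M_0\cdot C=O_j(D\Lambda)\quad(0\le j\le n).
\end{equation}

We claim that $C$ has genus $O(\Lambda)$. Let $t_1,\dots,t_{2r+2}$ be the
affine coordinates. Fix a smooth dense open set $Z^\circ\subset Z$ on which
the cotangent bundle is free. We may assume that the model contains
$Z^\circ$ and that $C$ meets it. For $i\ge2$, the plane curve
$\eta\circ g_i^n=\zeta_i$ has a polynomial parametrization, so the degree of
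its Gauss map is less than its own degree. Hence its conormal direction,
pulled back by $x_i$, is a map $C\to\PP^1$ of degree $O(\Lambda)$. These
$r-1$ directions cut out the tangent line of $C$. By Cramer's rule, the map
$[dt_1:\dots:dt_{2r+2}]$ has degree $O(\Lambda)$ on $C$.

Now $2g(C)-2$ is this degree plus $\sum_p\min_j\ord_p(dt_j)$. The term at
$p$ is zero on $Z^\circ$ and negative at infinity. At any other point it is
bounded by the order at $p$ of a fixed non-zero regular function that
vanishes on $Z\setminus Z^\circ$, and we may assume that this function does
not vanish on $C$. This proves the claim.

\textbf{Step 3.} Put $c_n=(M_0\cdot C)/(M_1\cdot C)\asymp1$. The bundle
$\overline L=(\overline M_0-c_n\overline M_1)/D$ has degree zero on $C$, and
$-\overline L^2\le O(\Lambda/D)$ by \eqref{eq:curve}. Take a totally
imaginary field of definition of $C$ containing $k$. For a complex
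embedding $\sigma$, let $\mu$ and $\mu_0$ be the curvature measures of
$\overline L$ and $\overline M_0/D$ on $C_\sigma$. For an open set
$U\subset C_\sigma$, put
\[
\EE(U)=\sup_{\psi\in C_c^\infty(U)}
\Bigl(2\int\psi\,\mu-\int d\psi\wedge d^c\psi\Bigr)\ge0 .
\]

Modify the metric of $\overline L$ by arbitrary smooth functions at the
infinite places, and apply the arithmetic Hodge index theorem \cite{YZ}.
We find that the average of $\EE(C_\sigma)$ over $\sigma$ is
$O(\Lambda/D)$. (For an energy estimate of this kind on $\PP^1$, see
\cite{FR}.)

Put $w_0=\log^+\|\cdot\|$ and $w_j=\log^+|1/R_j|$. Each $w_j$ is minus the
logarithm of the norm of a section of $\overline H_j$ whose norm is at most
$1$ at every place. By \eqref{eq:curve}, the average of $\int w_j\,\mu_0$ is
$O_j(\Lambda)$. By $(**)$, one embedding $\sigma$ satisfies all these
bounds. Passing to a subsequence of the $n$ and conjugating the data, we
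assume that $\sigma|_k$ is the inclusion and that $c_n\to c>0$.

\textbf{Step 4.} The mass of $\mu_0$ is $\asymp\Lambda$, and the bound for
$w_0$ shows that half of it lies in a fixed ball. Lemma~\ref{lem:discs}
below provides at least $\varepsilon\Lambda$ disjoint discs
$\gamma\colon\DD\to C_\sigma$, with images in a fixed ball, such that
$\mu_0(\gamma(\frac13\DD))\ge\varepsilon$. The function $\EE$ is
superadditive on disjoint open sets. By $(**)$, one of these discs
$\gamma_n$ satisfies
\[
\EE(\gamma_n(\DD))=O(1/D),\qquad
\int_{\gamma_n(\DD)}w_j\,\mu_0=O_j(1)\quad(j\le n).
\]

By Montel's theorem, we may assume that $\gamma_n$ converges to
$\gamma\colon\DD\to Z(\CC)$. For every test function $\psi$ on $\DD$, we
have
\[
\Bigl|\int\psi\,\gamma_n^*\mu\Bigr|^2
\le\EE(\gamma_n(\DD))\int d\psi\wedge d^c\psi\longrightarrow0 .
\]
By Theorem~\ref{thm:henon}(1), the function
$(G_0\circ x_0-c\,G_1\circ x_1)\circ\gamma$ is therefore harmonic. The lower
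bound for the mass shows that $G_0\circ x_0\circ\gamma$ is not. By
Corollary~\ref{cor:disc}, $R_j\circ\gamma=0$ for some $j$. But then
$w_j\circ\gamma_n\to\infty$ uniformly on $\frac13\DD$, which contradicts the
bound for the integral of $w_j$.
\end{proof}

The proof of the remaining lemma adapts Dujardin's argument for the
geometric intersection of laminar currents \cite{Du}.

\begin{Lemma}\label{lem:discs}
Let $C_n$ be compact Riemann surfaces with non-constant meromorphic maps
$t=(t_1,\dots,t_m)$ to $\CC^m$. Assume that the genus of $C_n$ and the
degrees of the $t_j$ are $O(\Lambda_n)$. Let $v_n$ be continuous
plurisubharmonic functions on $\CC^m$ converging locally uniformly to $v$.
Suppose that $dd^c(v_n\circ t)$ has mass at least $c\Lambda_n$ over a fixed
ball $B$, where $c>0$. Then there is $\varepsilon>0$ such that, for large
$n$, there are at least $\varepsilon\Lambda_n$ disjoint holomorphic
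embeddings $\gamma\colon\DD\to C_n$ for which $t\circ\gamma$ is uniformly
bounded and $\gamma(\frac13\DD)$ has mass at least $\varepsilon$.
\end{Lemma}

\begin{proof}
We ignore the constant coordinates. Let $\rho>0$ be small. A \emph{sheet}
is a connected component of $t_j^{-1}(D(a,4\rho))$, where
$a\in\rho\ZZ[\sqrt{-1}]$. Call it \emph{good} if $t_j$ is injective on it
and no $t_i$ takes any of the values $0,1,\infty$ on it. A sheet of degree
$d$ contains at least $d-1$ ramification points, counted with multiplicity.
So the degrees of the bad sheets add up to $O(\Lambda_n)$, uniformly in
$\rho$.

Cover $B$ by polydiscs $P(a,\rho)$ with $a\in(\rho\ZZ[\sqrt{-1}])^m$. A
component $V$ of $t^{-1}(P(a,2\rho))$ lies, for each $j$, in a sheet over
$D(a_j,4\rho)$. Call $V$ \emph{bad} if all these sheets are bad. The area
of $V$ is the sum of the areas of its projections, and the polydiscs have
bounded overlap. Hence the total area of the bad components is
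$O(\rho^2\Lambda_n)$.

Let $\chi$ be a cut-off function supported in $P(a,2\rho)$, equal to $1$ on
$P(a,\rho)$, with second derivatives $O(\rho^{-2})$. The mass of $V$ over
$P(a,\rho)$ is at most
\[
\int_V(v_n-v(a))\,dd^c\chi
\le C\rho^{-2}\bigl(\operatorname{osc}_{P(a,2\rho)}v+o(1)\bigr)
\operatorname{area}(V).
\]
Since $v$ is continuous, we can fix $\rho$ so that these masses add up to
less than $c\Lambda_n/2$ for the bad components.

A mass of at least $c\Lambda_n/2$ is thus carried by the parts over
$D(a_j,\rho)$ of good sheets, each part containing a point of $t^{-1}(B)$.
By Schottky's theorem, $t$ is uniformly bounded on these sheets over
$D(a_j,3\rho)$. Hence each part has bounded mass. There are $O(\Lambda_n)$
of them, so at least $\varepsilon\Lambda_n$ have mass at least
$\varepsilon$, for some $\varepsilon>0$. After decreasing $\varepsilon$, we
may assume that these have the same $j$ and $a_j$, and so are disjoint.
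Their parts over $D(a_j,3\rho)$ are the required discs.
\end{proof}

\section{Intersections with special subvarieties}\label{sec:special}

In this section we prove Theorems~\ref{thm:A} and~\ref{thm:B}. We first
introduce some terminology.

A \emph{side} is a pair $e=(i,\pm)$, and $\bar e=(i,\mp)$ is its opposite.
We put $x_e=x_i$, $f_e=f_i^{\pm1}$ and $\hh_e=\hh_{f_e}\circ x_e$. Sides
$e,e'$ are \emph{linked on $Z$} if $x_{e'}=u\circ x_e$ on $Z$ for a link $u$
from $f_e$ to $f_{e'}$.

For a weakly special $W$, take both sides of the base index of each block
with $S=\Aff^2$, and one side of the base index of each mirror block. We
call these the \emph{basic sides} of $W$. There are $\dim W$ of them, and
every side that is non-constant on $W$ is linked on $W$ to one of them.

Throughout the section, $Z\subset X$ is irreducible, and $(z_k)$ is a
generic sequence in $Z$ with
\[
z_k\in V_k,\qquad V_k\text{ special},\qquad\dim V_k\le\nu .
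\]
Heights are evaluated at $z_k$, and we pass to subsequences freely. We may
assume that the sides that are non-constant on $V_k$ fall into at most
$\nu$ \emph{classes}, independent of $k$, of sides linked on $V_k$. The
remaining sides have $\hh_e=0$.

Suppose that $e,e'$ lie in one class but are not linked on $Z$. By
Theorem~\ref{thm:Lamy} and genericity, we may assume that
$x_{e'}=uf_e^{n_k}(x_e)$ at $z_k$, with $u$ fixed and $n_k\to\pm\infty$.
Then
\begin{equation}\label{eq:ratio}
\hh_{e'}\asymp\delta^{n_k}\hh_e,\qquad
\hh_{\bar e'}\asymp\delta^{-n_k}\hh_{\bar e}.
\end{equation}

\begin{Proposition}\label{prop:large}
Assume that $h(z_k)\to\infty$. Let $W\supset Z$ be weakly special of
minimal dimension. Then there are sets $I\subset E$ of basic sides of $W$
such that
\[
|E|\ge\dim W-\nu,\qquad\dim x_I(Z)+|E\setminus I|<\dim Z .
\]
\end{Proposition}

\begin{proof}
The basic sides are non-constant and pairwise unlinked on $Z$. Otherwise we
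could lower $\dim W$ by replacing some $S$ by a point, by merging two
blocks, or by replacing some $S=\Aff^2$ by a mirror.

We may assume that each ratio $\hh_e/h(z_k)$ converges. Let $E$ consist of
the basic sides for which the limit is zero. By \eqref{eq:ratio}, each
class contains at most one basic side outside $E$. Thus $|E|\ge\dim W-\nu$.
If no $I$ as stated exists, then Rado's theorem gives $\dim Z$ elements of
$E$ to which Proposition~\ref{prop:height} applies with $b=0$. This yields
$h(z_k)=O(1)+o(h(z_k))$, which is absurd.
\end{proof}

\begin{Proposition}\label{prop:count}
Let $W\supset Z$ be special of minimal dimension. Then
\[
\dim W\le\nu+\max\{\dim Z,\ 2\dim Z-3\}.
\]
If $h(z_k)$ is bounded, then $\dim W\le\nu+\dim Z$.
\end{Proposition}

\begin{proof}
By minimality, no basic side of $W$ is constant on $Z$ with a periodic
value. Two distinct basic sides can be linked on $Z$ only if they are
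opposite and their common value is a constant lying on no mirror. In that
case they belong to different classes. So \eqref{eq:ratio} applies to any
two basic sides in one class.

Put $s_e=1+h(x_e(z_k))$, so that $s_e\asymp1+\hh_e+\hh_{\bar e}$ by
Theorem~\ref{thm:heights}. We may assume that all $s_e$, $s_e/s_{e'}$ and
$\hh_e/s_e$ converge in $[0,\infty]$. Sort the sides into \emph{levels}
$0,1,\dots,q$ by the order of growth of $s_e$. Level $0$, which may be
empty, consists of the sides with $s_e$ bounded. Let $K_a\subset\Qb(Z)$ be
generated by the $x_e$ of level at most $a$, let $K_{-1}=\Qb$, and put
$d_a=\operatorname{tr.deg}K_a/K_{a-1}$. Then $\sum_ad_a=\dim Z$.

Call a basic side \emph{negligible} if $\hh_e=o(s_e)$, and \emph{essential}
otherwise. Let $E_a$ be the set of negligible sides of level $a$. Negligible
sides are non-constant, and hence pairwise unlinked, on $Z$.

\textbf{Step 1.} We show that
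\begin{equation}\label{eq:negligible}
|E_0|\le d_0,\qquad|E_a|\le d_a-1\quad(a\ge1).
\end{equation}
The first inequality is Theorem~\ref{thm:C}, applied to the closure of
$x_{E_0}(Z)$.

Let $a\ge1$, and let $t$ be a transcendence basis of $K_{a-1}$ chosen among
the coordinates. If $e$ has level $a$, then $1+h(t(z_k))=o(s_e)$. So $x_e$
is not algebraic over $K_{a-1}$, and $d_a\ge1$. If $|E_a|\ge d_a$, choose a
minimal non-empty $I\subset E_a$ such that $x_I$ has transcendence degree
at most $|I|$ over $K_{a-1}$. This degree is then equal to $|I|$, and
Proposition~\ref{prop:height} applies to the closure of $(t,x_I)(Z)$. It
gives $s_e=o(s_e)$ for $e\in I$, a contradiction.

\textbf{Step 2.} Every essential side belongs to a class. In each class
that contains essential sides, let $e$ be the one for which $\hh_e$ has the
smallest order of growth, and call the others \emph{derived}. For a derived
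side $e'$ of this class, \eqref{eq:ratio} holds with $n_k\to+\infty$. Thus
\[
s_{e'}\asymp\delta^{n_k}s_e,\qquad\hh_{\bar e'}=o(s_{e'}).
\]
Hence the level $a$ of $e'$ exceeds that of $e$. The block of $W$
containing $e'$ is not a mirror block, since there
$\hh_{\bar e'}\asymp\hh_{e'}$. So $\bar e'$ is basic and belongs to $E_a$.
If $l_a$ is the number of derived sides of level $a$, we obtain
$l_a\le|E_a|$. With \eqref{eq:negligible}, this gives
\begin{equation}\label{eq:total}
\dim W-\nu\le d_0+\sum_{a=1}^q(d_a-1+l_a)
\le d_0+2\sum_{a=1}^q(d_a-1).
\end{equation}
If $q=0$, the right-hand side is $\dim Z$. If $q\ge2$, or if $q=1$ and
$d_0\ge1$, it is at most $2\dim Z-3$.

\textbf{Step 3.} It remains to treat the case $q=1$, $d_0=0$, in which all
sides of level $0$ are constant on $Z$. Let $e'_1,\dots,e'_l$ be the derived
sides. Then $x_{e'_j}(z_k)=u_jf_{e_j}^{n_{j,k}}(p_j)$ with fixed points
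$p_j\in\Aff^2(\Qb)$. The $e'_j$ have the same level, so the differences
$n_{j,k}-n_{1,k}$ are bounded. Along a subsequence, the points
$(x_{e'_j}(z_k))_j$ therefore lie in a single orbit of
$F=\prod_jf_{e'_j}$.

Let $B$ be the closure of the image of $Z$ in $(\Aff^2)^l$. By Bell's
theorem \cite{Be}, the times at which this orbit meets $B$ form a finite
union of arithmetic progressions and a finite set. Since our sequence is
dense in $B$, one of the progressions is dense in $B$, so $B$ is
$F$-periodic. The $x_{e'_j}$ are non-constant and pairwise unlinked, so
$B=(\Aff^2)^l$ by Lemma~\ref{lem:periodic}. Thus $2l\le\dim Z$, and
\eqref{eq:total} gives
\[
\dim W-\nu\le\dim Z-1+\lfloor\tfrac12\dim Z\rfloor
\le\max\{\dim Z,\ 2\dim Z-3\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume $\dim Y\ge1$. A Zariski dense subset of $Y\cap X^{[c]}$
contains a generic sequence. Apply Proposition~\ref{prop:count} with
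$Z=Y$, $W=X$ and $\nu=2N-c$. We get $c\le\max\{\dim Y,2\dim Y-3\}$, and
$c\le\dim Y$ if the sequence has bounded height. This proves (2), (3) and
the case $\dim Y\le3$ of (1).

Let $Y$ be non-degenerate and $c=\dim Y+1$. By (2), we may assume that
$h(z_k)\to\infty$. No $x_i$ is constant on $Y$, so $W=X$ in
Proposition~\ref{prop:large}, and $|E|>\dim Y$. A set $I$ of sides involves
at least $|I|/2$ factors, whence $\dim x_I(Y)\ge\min\{|I|,\dim Y\}$. This
contradicts Proposition~\ref{prop:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $Y^{oa}\cap X^{[\dim Y]}$ contains a sequence whose height
tends to infinity. A subsequence $(z_k)$ is generic in some irreducible
$Z\subset Y$. Take $\nu=2N-\dim Y$, and let $W,E,I$ be as in
Proposition~\ref{prop:large}. Let $A$ be a component through $z_1$ of the
fibre of $x_I|_Z$. Fixing the $x_e$ with $e\in I$ defines a weakly special
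$W'\supset A$ with $\dim W'\le\dim W-|I|$. We have
$\dim A>|E\setminus I|\ge0$ and
\[
|E\setminus I|\ge\dim W-|I|-\nu\ge\dim Y-\codim W'.
\]
So $A$ is anomalous, although it contains $z_1\in Y^{oa}$. This proves the
first assertion.

If $Y^{oa}\cap X^{[\dim Y+1]}$ were infinite, it would contain a generic
sequence of some irreducible $Z\subset Y$ of positive dimension. By the
first assertion, this sequence has bounded height.
Proposition~\ref{prop:count} with $\nu=2N-\dim Y-1$ gives a special
$W\supset Z$ such that $\dim Z>\dim Y-\codim W$. Then $Z$ is anomalous,
which is again a contradiction.
\end{proof}

\end{document}
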